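\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ia}{i\mathfrak{a}_\R^*}
\newcommand{\spec}{\mathbf{spec}}
\newcommand{\cond}{\mathbf{C}}
\newcommand{\paren}[1]{\left( #1 \right)}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\wbar}[1]{\overline{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gap}{gap}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title[Kuznetsov, Keating and Snaith on GL($n$)]{Kuznetsov, Keating and Snaith on GL($n$):\\ The forms of full level.}
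\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\ge1$ and every $n\ge 2k+1$, we evaluate the $2k$-th moment of the central $L$-values of the Hecke-Maass cusp forms of full level on $GL(n)$, in the spectral aspect, with the usual adjoint weights and a power-saving error term.
The answer is the polynomial of degree $k^2$ conjectured by Conrey, Farmer, Keating, Rubinstein and Snaith, so each of the Keating-Snaith constants occurs, unconditionally, in a family of $L$-functions over $\Q$.
The spectral parameters are taken in general position and may be confined to a ball of radius $T^\epsilon$ at height $T$.
The main step shows that the Kloosterman terms of the Kuznetsov formula are negligible for certain Dirichlet polynomials whose length is a high power of the conductor.
As an application, we find $L$-functions with no zero within $c\sqrt{n}$ mean spacings of the central point.
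\end{abstract}

\subjclass[2020]{Primary 11F72; Secondary 11F66, 11M50}

\maketitle

\section{Introduction}

In \cite{But}, Buttcane combines Stade's formula with Kontorovich-Lebedev inversion to build a Kuznetsov formula on $GL(3)$, and he deduces a Weyl law which counts each form $\varphi$ with the weight $1/L(1,\Ad\varphi)$.
A principal use of such formulae is to average $L$-functions, and from this point of view the Weyl law is the moment of order zero.
The higher moments are predicted by Keating and Snaith \cite{KS} and, with all lower-order terms, by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}.
We prove their conjecture on $GL(n)$ for the even moments of order less than $n$.

Let $n\ge3$, and let $\mathcal{S}$ be an orthonormal basis of Hecke-Maass cusp forms on $PGL(n,\Z)\backslash PGL(n,\R)/PO(n)$.
The spectral parameters of $\varphi\in\mathcal{S}$, defined up to permutation, form a point
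\[ \mu_\varphi\in\mathfrak{a}_\C^*:=\set{\mu\in\C^n : \mu_1+\dots+\mu_n=0}, \]
and we write $\ia$ for the subspace $\Re\mu=0$.
A point of $\ia$ is in \emph{general position} if its entries are distinct and nonzero.
With $D=n(n-1)/2$, the conductor and the spectral density at a point $\mu$ of size $T$ in general position are
\[ \cond(\mu)=\prod_j\frac{\abs{\mu_j}}{2\pi}\asymp T^n, \qquad
\spec(\mu)=c_n\prod_{i<j}\abs{\mu_i-\mu_j}\tanh\tfrac{\pi}{2}\abs{\mu_i-\mu_j}\asymp T^D, \]
where the constant $c_n>0$ is fixed in section \ref{sect:Spectral}.

For $s\in\C^m$ and $S\subset\set{1,\dots,m}$, put
\[ s_S=\sum_{i\in S}s_i, \qquad Z_S(s)=\prod_{i\in S,\ j\notin S}\zeta(1+s_j-s_i). \]
When $m=2k$ and $S_0=\set{k+1,\dots,2k}$, the poles cancel in
\begin{align}
\label{eq:Pk}
	\mathcal{P}_k(s,X)=\sum_{\abs{S}=k}e^{X(s_{S_0}-s_S)}Z_S(s),
\end{align}
and $\mathcal{P}_k(X):=\mathcal{P}_k(0,X)$ is a polynomial of degree $k^2$ with leading coefficient
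\[ \frac{g_k}{(k^2)!}=\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}, \qquad g_1,g_2,g_3,\ldots=1,\ 2,\ 42,\ 24024,\ 701149020,\ \ldots; \]
see \cite[sections 1 and 2]{CFKRS}.
This is the conjectural moment polynomial for our family, whose arithmetic Euler product is identically one when $k<n$ by \eqref{eq:Cauchy} below.

\begin{thm}
\label{thm:Main}
	Let $n\ge3$ and $0\le 2k\le n-1$.
	There is some $\delta=\delta(n)>0$ with the following properties.
	If $\Omega\subset\ia$ is a compact, permutation-invariant set of points in general position, and its boundary has Minkowski dimension at most $n-2$, then
	\[ \sum_{\mu_\varphi\in T\Omega}\frac{\abs{L(\frac12,\varphi)}^{2k}}{L(1,\Ad\varphi)}
	=\int_{T\Omega}\mathcal{P}_k(\log\cond(\mu))\,\spec(\mu)\,d\mu+O\paren{T^{D+n-1-\delta}}. \]
	If $\mu'$ is in general position, $T^\epsilon\le M\le T^{1-\epsilon}$, and $\mathcal{B}\subset\ia$ is the set of points within distance $M$ of a permutation of $T\mu'$, then
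	\begin{align*}
	\sum_{\mu_\varphi\in\mathcal{B}}\frac{\abs{L(\frac12,\varphi)}^{2k}}{L(1,\Ad\varphi)}
	=&\int_{\mathcal{B}}\mathcal{P}_k(\log\cond(\mu))\,\spec(\mu)\,d\mu\\
	&+O\paren{T^DM^{n-1}\paren{T^{-\delta}+M^{-1/2}}}.
	\end{align*}
\end{thm}
In particular, the weighted mean of $|L(\frac12,\varphi)|^{2k}$ over $\mathcal{B}$ is asymptotic to $g_k(n\log T)^{k^2}/(k^2)!$.
We assume neither the Ramanujan conjecture nor any hypothesis on zeros, and there is no additional average along the critical line.
The rank does have to grow with $k$; the conjecture for all $k$ on a single group would imply the Lindel\"of hypothesis for these central values, and we do not prove it.
We also treat only the spherical forms.

The same formula holds with shifts, and this has a consequence for the zeros, whose mean spacing near the central point is $2\pi/\log\cond(\mu_\varphi)$.
\begin{cor}
\label{cor:Zeros}
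	There is an absolute constant $c>0$ such that for $n\ge3$, $\mu'$ in general position, $\epsilon>0$ and all sufficiently large $T$, some $\varphi\in\mathcal{S}$ with $\norm{\mu_\varphi-T\mu'}\le T^\epsilon$ satisfies
	\[ L(s,\varphi)\ne0 \qquad\text{on the disc}\qquad \abs{s-\tfrac12}\le\frac{c\sqrt{n}}{\log\cond(\mu_\varphi)}. \]
\end{cor}
The use of high moments to produce large gaps between zeros goes back to Hall \cite{Hall}.

We briefly describe what was known.
For the zeta function, the moment conjecture is known for $k\le2$.
For Dirichlet $L$-functions averaged over the modulus it is known for $k=3$ \cite{CIS,CLMR6} and, to leading order and with a short average in $t$, for $k=4$ \cite{CLMR8}.
Arbitrarily high moments have been obtained over function fields with a large constant field \cite{BDPW,MPPR}, but we have found no asymptotic formula in the literature that exhibits $g_k$, $k\ge5$, over a number field.
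In the spectral aspect on $GL(2)$, see \cite{Ivic} for the third and fourth moments and \cite{Qi} for the third moment in windows of length $T^\epsilon$.

In higher rank there are upper bounds for the fourth moment on $GL(3)$ in the spectral aspect \cite{BB}, for the sixth moment on $GL(3)$ in the level aspect \cite{BBM}, and, in Nelson's work on subconvexity \cite{Nelson}, for the moment of order $2n-2$ on $GL(n)$.
These reach higher orders than we do, but give no asymptotic formula.
The closest asymptotic results are those of Jana \cite{Jana}, Jana and Nunes \cite{JN}, Yang \cite{Yang}, and Dobrowolski, Jana and Nunes \cite{DJN} on the second moment of the Rankin-Selberg convolution with a fixed cusp form, where the main term is linear in the logarithm of the conductor.
Jana asks whether the constants of random matrix theory appear when the fixed form is replaced by an Eisenstein series, and he points out the difficulty of regularizing the resulting periods.
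His family has about $\cond^{n-1}$ members of conductor at most $\cond$; our shortest windows contain about $\cond^{(n-1)/2}$.

Our method needs no regularization and no estimate for a Kloosterman sum.
The Dirichlet coefficients of
\[ \prod_{i\le r}L(\tfrac12+z_i,\varphi)\Big/\prod_{i<j}\zeta(1+z_j-z_i) \]
are integrals of the Whittaker function over the lower triangular subgroup of $GL(r)$.
They play the part of the Schur functions in Bump and Gamburd's treatment of random matrices \cite{BG}.
We show that a smooth sum of these coefficients is an integral of $\varphi$ over lattices whose short vectors are under control.
Two such lattices can only be matched by an element of the mirabolic subgroup, and that subgroup contributes just the diagonal term of the Kuznetsov formula.
The functional equations always bring the lengths of the sums into the range where this works.
Multiplying by the Vandermonde determinant of the shifts removes the poles of the zeta functions, and the terms of \eqref{eq:Pk} then appear one at a time.

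Several ingredients are borrowed.
The integral over the lower triangular group is the open-orbit form of a Rankin-Selberg integral, as in \cite{LLSS}, and the row-by-row Fourier inversion follows \cite{JPSS}.
Stade's formula is used to locate the mass of a Whittaker function as in \cite{Blomer}.
To remove the continuous spectrum we use the relation between Hecke and Laplace eigenvalues exploited by Lindenstrauss and Venkatesh \cite{LV}; see also \cite{FL}.

\section{Results}
\label{sect:Results}
Fix a compact, permutation-invariant set $\Omega_0$ of points in general position, and let $T$ be large.
Throughout, $\eta>0$ is a small constant which depends only on $n$; it is chosen in section \ref{sect:Kuz}.
A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$.
Exponents written $O(1)$ are independent of this $A$.

Let $\pi$ denote a collection of parameters $(\mu_\pi,(\alpha_p)_p)$, where each $\alpha_p$ is a semisimple conjugacy class in $SL(n,\C)$ with eigenvalues $\alpha_{p,j}$.
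We set $L(s,\pi)=\prod_p\det(1-p^{-s}\alpha_p)^{-1}$ and $\tilde\pi=(-\mu_\pi,(\alpha_p^{-1})_p)$.
We compare two positive measures on these parameters.
The first, $d\pi$, is the spectral measure of the Kuznetsov formula (section \ref{sect:Spectral}).
It gives mass $1/L(1,\Ad\varphi)$ to each $\varphi\in\mathcal{S}$, and the rest of it lies on the continuous spectrum.
The second is
\[ d_0\pi=\spec(\mu)\,d\mu\prod_p d\alpha_p, \]
where $\mu\in\ia$ and $d\alpha_p$ is the Haar probability measure on $SU(n)$.
Both will be multiplied by a factor $0\le w(\mu)\le1$, defined in \eqref{eq:w}, which satisfies
\begin{align}
\label{eq:wAsymp}
	w(\mu)=1+O\paren{T^{-\eta/(2n^3)}}, \qquad \mu\in T\Omega_0.
\end{align}

To detect the continuous spectrum, put $\alpha_{p,J}=\prod_{j\in J}\alpha_{p,j}$ and
\begin{align}
\label{eq:Qp}
	E_p(\pi)=\prod_{1\le\abs{I}=\abs{J}<n}\paren{1-\alpha_{p,J}\,p^{\mu_I}}\paren{1-\alpha_{p,J}^{-1}\,p^{-\mu_I}}, \quad
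	Q_p=\int_{SU(n)}E_p\,d\alpha_p-E_p,
\end{align}
where $I$ and $J$ run through subsets of $\set{1,\dots,n}$.
In what follows, $Q$ is either $1$ or a product $Q_pQ_q$ with primes $p,q\le T^\eta$.

For $0\le r\le n-1$, define coefficients $d_\pi(\ell)$ by
\begin{align}
\label{eq:dDef}
	\frac{1}{Z(z)}\prod_{i=1}^rL(\tfrac12+z_i,\pi)=\sum_{\ell}\frac{d_\pi(\ell)}{\ell_1^{z_1}\cdots\ell_r^{z_r}}, \qquad Z(z):=\prod_{i<j}\zeta(1+z_j-z_i).
\end{align}
Here $\ell$ runs through the $r$-tuples of positive rationals for which every $\ell_i\ell_{i+1}\cdots\ell_r$ is an integer.
The series converges absolutely at $\Re z=\sigma_r:=(2,4,\dots,2r)$, uniformly on the supports of both measures, and on those supports $\wbar{d_\pi}=d_{\tilde\pi}$.
For $x\in\R^r$, set
\[ \Box(x)=\set{\ell\in\R_+^r : T^{x_i-\eta}\le\ell_i\le T^{x_i+\eta}}, \qquad \gap(x)=\min\Bigl(1,\ \min_{i\le r}\,(n-i-x_i)\Bigr), \]
where an empty minimum is $+\infty$.

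We call a smooth symmetric function $F$ on $\ia$ \emph{band-limited} if it is supported on $T\Omega_0$ and, for some constants $C_0$ and $R_0$,
\[ F\ll T^{C_0}, \qquad \widehat{F}(\xi):=\int_{\ia}F(\mu)e^{-\langle\mu,\xi\rangle}d\mu\ll_A(T\norm{\xi})^{-A} \quad\text{for }\norm{\xi}\ge R_0. \]
Here $\xi$ is real with $\sum\xi_j=0$.
Functions supported on $T\Omega_0$ are extended by zero to $\mathfrak{a}_\C^*$.

The first result is an orthogonality relation.
\begin{thm}
\label{thm:Orth}
	Let $0\le r,r'\le n-1$, and let $x\in\R^r$ and $x'\in\R^{r'}$ lie in fixed bounded sets, with $\gap(x)+\gap(x')\ge\frac12$.
	Let $V(\ell,\ell',\mu)$ be smooth and supported on $\Box(x)\times\Box(x')\times T\Omega_0$.
	Suppose $V$ and each of its derivatives in $\log\ell_i$, $\log\ell_i'$ is band-limited in $\mu$, uniformly in $\ell,\ell'$ and with the same $C_0,R_0$.
	Then
	\[ \int Q(\pi)\sum_{\ell,\ell'}d_\pi(\ell)\wbar{d_\pi(\ell')}\,V(\ell,\ell',\mu_\pi)\,w(\mu_\pi)\,(d\pi-d_0\pi) \]
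	is negligible.
\end{thm}
The hypothesis limits the $\ell_i$ separately.
Their product may be about $T^D$, while the conductor is only $T^n$.

Next, write $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, and for $s\in\C^m$ and $S\subset\set{1,\dots,m}$ define
\begin{align*}
	\chi(s_i,\mu)=&\prod_{j=1}^n\frac{\Gamma_\R(\frac12-s_i-\mu_j)}{\Gamma_\R(\frac12+s_i+\mu_j)}, \qquad \chi_S(s,\mu)=\prod_{i\in S}\chi(s_i,\mu), \\
	L_S(s,\pi)=&\prod_{j\notin S}L(\tfrac12+s_j,\pi)\prod_{i\in S}L(\tfrac12-s_i,\tilde\pi).
\end{align*}
A \emph{weight} is a smooth symmetric function $H\ge0$ on $\ia$, supported on $T\Omega_0$, whose derivatives of each order $a\ge0$ are $O_a(T^{-a\epsilon})$ for some fixed $0<\epsilon<1$.
We put $\norm{H}=\int H\,\spec\,d\mu$.
On the whole spectrum, the recipe of \cite{CFKRS} is correct to all orders:
\begin{thm}
\label{thm:Recipe}
	Let $H$ be a weight, $0\le m\le n-1$ and $S_0\subset\set{1,\dots,m}$.
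	For bounded $s$ with $\abs{\Re s_i}\le\frac15$,
	\begin{multline*}
	\int H(\mu_\pi)L_{S_0}(s,\pi)\,w(\mu_\pi)\,d\pi\\
	=\int_{\ia}H(\mu)\sum_S\frac{\chi_S(s,\mu)}{\chi_{S_0}(s,\mu)}Z_S(s)\,w(\mu)\,\spec(\mu)\,d\mu+O_A(T^{-A}).
	\end{multline*}
	If $s\ll1/\log T$ and $p,q\le T^\eta$, then also
	\begin{align}
	\label{eq:Twisted}
		\int H(\mu_\pi)L_{S_0}(s,\pi)\,Q_pQ_q\,w(\mu_\pi)\,d\pi\ll_A c_{p,q}\norm{H}(\log T)^{O(1)}+T^{-A},
	\end{align}
	where $c_{p,q}=(pq)^{-1/2}$ for $p\ne q$ and $c_{p,p}=1$.
\end{thm}

The bound \eqref{eq:Twisted} lets us discard the continuous spectrum.
\begin{thm}
\label{thm:Cusp}
	Let $H$ be a weight, $m=2k\le n-1$, $S_0=\set{k+1,\dots,2k}$ and $s\ll1/\log T$.
	Then, with $\delta=\eta/(3n^3)$,
	\begin{align*}
	\sum_{\varphi\in\mathcal{S}}H(\mu_\varphi)\frac{L_{S_0}(s,\varphi)}{L(1,\Ad\varphi)}
	=&\int_{\ia}H(\mu)\,\mathcal{P}_k(s,\log\cond(\mu))\,\spec(\mu)\,d\mu\\
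	&+O_A\paren{T^{-\delta}\norm{H}+T^{-A}}.
	\end{align*}
\end{thm}
Theorem \ref{thm:Main} and Corollary \ref{cor:Zeros} are deduced from this in section \ref{sect:Weyl}.

\section{Background}
Let $\A=\R\times\A_f$ be the adeles of $\Q$, and let $\psi$ be the character of $\Q\backslash\A$ which is $e(x)=e^{2\pi ix}$ on $\R$ and unramified at every prime.
Let $N\subset GL(n)$ be the upper triangular unipotent group, with $\psi(u)=\psi(\sum u_{i,i+1})$.
For a unipotent group $U$, the quotient $[U]=U(\Q)\backslash U(\A)$ has volume one.
We write $e_i$ for the standard row vectors and $E_{ij}$ for the elementary matrices, and we place $GL(r)$ in the upper left corner of $GL(n)$.
The mirabolic subgroup is $P=\set{g : e_ng=e_n}$.
It embeds in $PGL(n)$ as the stabilizer of the line through $e_n$.

For an adelic vector or invertible matrix we use the heights
\[ \norm{v}=\prod_{p\le\infty}\max_i\abs{v_i}_p, \qquad \norm{g}=\prod_{p\le\infty}\max_{i,j}\paren{\abs{g_{ij}}_p,\abs{(g^{-1})_{ij}}_p}, \]
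so that $\norm{vg}\ll\norm{v}\norm{g}$.

\subsection{The Whittaker functions}
Let $Y$ be the group of matrices $y=\diag(t_1,\dots,t_{n-1},1)$ with $t_i>0$, and give it the measure $dy=\prod t_i^{2i-n-1}dt_i$.
For unitary generic $\pi$, let $W_\pi=W_\mu\prod_pW_{\alpha_p}$ be the spherical Whittaker function, normalized by $W_{\alpha_p}(1)=1$ and $\int_Y\abs{W_\mu}^2dy=1$.
The last integral is the norm in the Kirillov model, which is $GL(n,\R)$-invariant \cite{Baruch}.
For $\mu\in\ia$ and $t>0$, Stade's formula \cite[Theorem 1.1]{Stade} reads
\begin{align}
\label{eq:Stade}
	\int_Y\abs{W_\mu(y)}^2(\det y)^{t-1}dy=\frac{\Gamma_\R(n)}{\Gamma_\R(nt)}\prod_{i,j}\frac{\Gamma_\R(t+\mu_i-\mu_j)}{\Gamma_\R(1+\mu_i-\mu_j)}.
\end{align}
We define
\begin{align}
\label{eq:w}
	w(\mu)=\int_{Y_T}\abs{W_\mu(y)}^2dy, \qquad Y_T=\set{y\in Y : T^{n-i-\eta}\le t_i\le T^{n-i+\eta}}.
\end{align}

To prove \eqref{eq:wAsymp}, let $\mu\in T\Omega_0$, $\theta=\eta/n^3$ and $y_i=t_i/t_{i+1}$, with $t_n=1$.
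Let $X$ run through an orthonormal basis of the Lie algebra for an $O(n)$-invariant inner product.
Then
\[ (2\pi y_i)^2\abs{W_\mu(y)}^2=\abs{E_{i,i+1}W_\mu(y)}^2\ll\sum_X\abs{XW_\mu(y)}^2. \]
The sum is right $O(n)$-invariant, so its integral over $Y$ is $\sum_X\norm{XW_\mu}^2$, a constant multiple of the Laplace eigenvalue.
This is $O(T^2)$, so the set $y_i>T^{1+\theta}$ has mass $O(T^{-2\theta})$ for the probability measure $\abs{W_\mu}^2dy$.
At $t=\frac12$, the right side of \eqref{eq:Stade} is $O(T^{-D/2})$, so the set $\det y<T^{D-\theta}$ has mass $O(T^{-\theta/2})$.
Since $\det y=\prod y_i^i$, outside these sets we have $T^{-D\theta}\le y_i/T\le T^\theta$ for all $i$, and hence $y\in Y_T$.

\subsection{The spectral expansion}
\label{sect:Spectral}
A \emph{test function} is a smooth, compactly supported function $f$ on $PGL(n,\A)$ which is bi-invariant under the standard maximal compact subgroup.
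It acts on spherical vectors with parameters $\pi$ by a scalar $\hat f(\pi)$.
Set
\[ K(g,g')=\sum_{\gamma\in PGL(n,\Q)}f(g^{-1}\gamma g'), \qquad K_P(g,g')=\sum_{\gamma\in P(\Q)}f(g^{-1}\gamma g'). \]
The number of nonzero terms is bounded by a polynomial in $\norm{g}$, $\norm{g'}$ and the height of the support of $f$.
For either kernel, a superscript $\psi$ denotes the Whittaker coefficient in both variables:
\[ K^\psi(g,g')=\int_{[N]}\int_{[N]}K(ug,u'g')\wbar{\psi(u)}\psi(u')\,du\,du'. \]

Langlands' spectral expansion \cite{MW} of $K$ converges absolutely and locally uniformly.
Only the cusp forms and the Eisenstein series induced from cusp forms have nonzero Whittaker coefficients.
By uniqueness of Whittaker models, there is thus a positive measure $d\pi$ with
\begin{align}
\label{eq:Spectral}
	K^\psi(g,g')=c_n'\int\hat f(\pi)\,W_\pi(g)\wbar{W_\pi(g')}\,d\pi.
\end{align}
By the Rankin-Selberg method \cite{JS}, we may choose $c_n'>0$ so that each $\varphi\in\mathcal{S}$ has mass $1/L(1,\Ad\varphi)$.
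Of the remaining part of $d\pi$ we need only its support, which consists of isobaric sums of two or more unitary cuspidal representations that are spherical at every place.
On the support of $d\pi$ we have $\abs{\Re\mu_j}<\frac12$ and $\abs{\alpha_{p,j}}^{\pm1}\le p^{1/2}$, and, as multisets, $\wbar{\mu}=-\mu$ and $\wbar{\alpha_p}=\alpha_p^{-1}$.

Apply \eqref{eq:Spectral} with $g=g'\in Y_T$ and $f=f_1*f_1^*$, where $f_1$ is a spherical approximate identity of radius a small multiple of $1/X$.
Then $\hat f\ge0$, and $\hat f\gg1$ for $\norm{\mu}\le X$, so we obtain the crude bound
\begin{align}
\label{eq:Crude}
	\int_{\norm{\mu_\pi}\le X}w(\mu_\pi)\,d\pi\ll(TX)^{O(1)}, \qquad X\ge1.
\end{align}

Now consider $K_P^\psi$.
The double coset $N(\Q)\gamma N(\Q)$ of a monomial matrix $\gamma\in P(\Q)$ contributes zero unless $\psi(\gamma^{-1}u\gamma)=\psi(u)$ on $N\cap\gamma N\gamma^{-1}$.
If $\gamma\in GL(i)$ with $i<n$, then $\gamma^{-1}E_{i,i+1}\gamma$ is a multiple of some $E_{j,i+1}$ with $j\le i$.
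The condition forces it to equal $E_{i,i+1}$, so $\gamma\in GL(i-1)$.
By descending induction only $\gamma=1$ contributes, and
\begin{align}
\label{eq:Diagonal}
	K_P^\psi(g,g')=\int_{N(\A)}f(g^{-1}ug')\psi(u)\,du=c_n'\int\hat f(\pi)\,W_\pi(g)\wbar{W_\pi(g')}\,d_0\pi.
\end{align}
The second equality is Whittaker inversion in the variable $g$ at each place.
At a prime, this is the Casselman-Shalika formula \cite{CS} together with the orthogonality of the characters of $SU(n)$.
At infinity, it is Kontorovich-Lebedev inversion (\cite[chapter 15]{Wallach}, \cite{GK}), whose density in our normalization is a constant times $\prod_{i\ne j}\Gamma_\R(1+\mu_i-\mu_j)/\Gamma_\R(\mu_i-\mu_j)$.
This is proportional to $\spec(\mu)$, and \eqref{eq:Diagonal} defines $c_n$.

\subsection{The test functions}
\begin{lem}
\label{lem:Test}
	For each $Q$ there is a linear map $F\mapsto f$ from band-limited functions to test functions such that
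	\begin{enumerate}
	\item $\hat f(\pi)=F(\mu_\pi)Q(\pi)+O_A((T+\norm{\mu_\pi})^{-A})$ on the supports of $d\pi$ and $d_0\pi$,
	\item each point of the support of $f$ has a representative $h\in GL(n,\A)$ with $\norm{h}\ll T^{c_1\eta}$, where $c_1$ depends only on $n$,
	\item the left and right derivatives of $f$ of total order $a$ are $O_a(T^{a+O(1)})$.
	\end{enumerate}
\end{lem}
\begin{proof}
Fix a radial bump function equal to one for $\norm{\xi}\le R_0$, and let $F_1$ be the inverse Fourier transform of its product with $\widehat F$.
Then $F_1-F$ is negligible on $\ia$.
Since $F_1$ is the convolution of $F$ with a fixed Paley-Wiener function, we have
\[ F_1(\mu)\ll_A T^{O(1)}\paren{1+\operatorname{dist}(i\Im\mu,T\Omega_0)}^{-A} \]
when $\Re\mu$ is bounded.
A unitary parameter $\mu\notin\ia$ has two entries with the same imaginary part, so for such $\mu$ the distance is $\gg T+\norm{\mu}$.
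As $Q\ll T^{O(1)}$, the function $\hat f=F_1Q$ satisfies (1).

Now $Q$ is a Laurent polynomial in $\alpha_p,\alpha_q,p^\mu,q^\mu$, symmetric in each set of variables, whose degree and coefficients are bounded in terms of $n$.
The Satake isomorphism and the spherical Paley-Wiener theorem \cite[chapter IV, section 7]{Helgason} therefore give a test function $f$ with this transform.
Its archimedean support has radius $O(1)+O_n(\eta\log T)$, and its supports at $p$ and $q$ have heights $p^{O_n(1)}$ and $q^{O_n(1)}$, which is (2).
Part (3) follows from the spherical inversion formula, because the derivatives of order $a$ of a tempered spherical function are $O_a((1+\norm{\mu})^a)$.
\end{proof}

\subsection{The functional equation}
Let $\pi$ be in the support of $d\pi$, with $\mu=\mu_\pi\in T\Omega_0$.
For $s\in\C$ we have $L(\frac12+s,\pi)=\chi(s,\mu)L(\frac12-s,\tilde\pi)$, and the only possible poles of this function are at $s=\frac12-\mu_j$.
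It is $O((T+\abs{s})^{O(1)})$ in the strip $\abs{\Re s}\le\frac13$, as are $\chi^{\pm1}$, and it is $O(T^{O(1)})$ for $\abs{\Re s}\le2n$, $\abs{\Im s}\le T^{1/4}$.
When $\Re s$ is bounded and $\abs{\Im s}\le T^{1/4}$, Stirling's formula gives
\begin{align}
\label{eq:Stirling}
	\chi(s,\mu)=&\ \chi(0,\mu)\,\cond(\mu)^{-s}\paren{1+O\paren{(1+\abs{s})^2/T}}, \qquad \abs{\chi(0,\mu)}=1,\\
\label{eq:Phase}
	\paren{\partial_{\mu_i}-\partial_{\mu_j}}\log\chi(s,\mu)=&\ \log\abs{\mu_j/\mu_i}+O(T^{-3/4}),
\end{align}
and the $\mu$-derivatives of $\log\chi$ of order $a\ge2$ are $O_a(T^{1-a})$.
Note that \eqref{eq:Phase} is bounded, so multiplying by a root number does not destroy band-limitation of a weight.

\subsection{The Vandermonde determinant}
Let $\Delta(s)=\prod_{i<j}(s_j-s_i)$ on $\C^m$.
If $\Phi$ is holomorphic on the closed polydisc of radius $\rho\le1$ about $s$, then
\begin{align}
\label{eq:Divide}
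	\Phi(s)\ll_m\rho^{-m(m-1)/2}\sup\abs{\Delta\Phi},
\end{align}
with the supremum taken over the polydisc.
Indeed, on the line $s+t(1,2,\dots,m)$, $\Delta$ is a polynomial in $t$ of degree $m(m-1)/2$ whose leading coefficient is a positive integer.
Some circle $\abs{t}=\rho'$ with $\rho/(2m)\le\rho'\le\rho/m$ stays at distance $\gg\rho$ from its roots, and we apply the maximum principle on that circle.

Each $\Delta Z_S$ is entire.
For each $j$, the function $\Delta\sum_{\abs{S}=j}\chi_SZ_S$ is alternating, so $\sum_{\abs{S}=j}\chi_SZ_S$ is holomorphic for $\abs{\Re s_i}<\frac12$.

\section{Unfolding}
Fix $0\le r\le n-1$ and $x$ in a bounded subset of $\R^r$.
Let $B_j\subset GL(j)$ be the lower triangular subgroup, and let $R_j\subset B_j$ consist of the matrices which agree with the identity outside row $j$.
Every element of $B_j$ is uniquely a product $b\rho$ with $b\in B_{j-1}$ and $\rho\in R_j$, where $b$ carries its first $j-1$ rows and $\rho$ carries the last.
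On these groups we use the product of multiplicative Haar measures in the diagonal entries and additive Haar measures in the others, giving $\widehat\Z^\times$ and $\widehat\Z$ volume one.
For $0\le j\le r$ and $b\in B_r(\A)$, put
\[ B^{(j)}=B_j(\R)\times B_r(\A_f), \qquad \ell(b)=\paren{\abs{b_{11}}_\A^{-1},\dots,\abs{b_{rr}}_\A^{-1}}. \]
The group $B_j(\Q)$ acts on $B^{(j)}$ from the left, and by the product formula it preserves both the measure and $\ell(b)$.

Let $U_{j+1}$ be the group of matrices $u_{j+1}(z)=1+\sum_{c\le j}z_cE_{c,j+1}$, and let $N_j=U_{j+2}\cdots U_n$, so that $N_0=N$.
For a function $\phi(g,\ell)$ on $P(\Q)\backslash P(\A)/P(\widehat\Z)\times\R_+^r$, set
\[ \phi_j(g,\ell)=\int_{[N_j]}\phi(ug,\ell)\wbar{\psi(u)}\,du. \]
This is left-invariant under $GL(j,\Q)$ and $U_{j+1}(\Q)$, so for $g\in P(\R)$ we may define
\[ I_j(\phi;g)=\int_{B_j(\Q)\backslash B^{(j)}}\phi_j(bg,\ell(b))\,db. \]
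We call $\phi$ \emph{tame} if it is smooth, vanishes unless $\ell\in\Box(x)$, and there is a constant $C_1$ such that
\begin{align}
\label{eq:Tame}
	\mathcal{D}\phi(g,\ell)\ll_{\mathcal{D}}T^a(T\norm{g})^{C_1}
\end{align}
for every left-invariant differential operator $\mathcal{D}$ of order $a$ on $P(\R)\times\R_+^r$.

\subsection{The finite places}
\begin{lem}
\label{lem:Support}
	Suppose a function on $P(\A)$ is right $P(\widehat\Z)$-invariant, transforms by $\psi$ under $N_j(\A)$ on the left, and is nonzero at $bg$, where $b\in B^{(j)}$ and $g\in P(\R)$.
	Then for $j<i\le r$, the number $M_i=\ell_i(b)\cdots\ell_r(b)$ is an integer, and the finite parts of the entries in row $i$ of $b$ lie in $M_{i+1}^{-1}\widehat\Z$, where $M_{r+1}=1$.
\end{lem}
\begin{proof}
At a prime $p$, write $b_p=u\,\diag(t_1,\dots,t_r)\,\kappa$ with $u$ upper unipotent and $\kappa\in GL(r,\Z_p)$, and put $t_{r+1}=1$.
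For $j<i\le r$, the group $1+\Z_pE_{i,i+1}$ lies in $N_j$, which is normal in $N$.
Right invariance under this group gives $\psi(\Z_pt_i/t_{i+1})=1$, and so $t_{j+1},\dots,t_r\in\Z_p$.
Consequently, all maximal minors of the rows $i,\dots,r$ of $b_p$ are integral.
For $c\le i$, the minor on the columns $c,i+1,\dots,r$ is $b_{ic}\,b_{i+1,i+1}\cdots b_{rr}$, and both claims follow.
\end{proof}

Modulo $B_j(\Q)$, the upper left $j\times j$ block of $b$ is an element of a fixed compact set times the real diagonal matrix with entries $\ell_i(b)^{-1}$.
Together with the lemma, this shows that for tame $\phi$ the integral $I_j(\phi;g)$ may be taken over a subset of $B^{(j)}$ which is independent of $\phi$ and $g$, has volume $T^{O(1)}$, and consists of elements of height $T^{O(1)}$.
The same holds if $\Box(x)$ is enlarged by a bounded factor.

\begin{lem}
\label{lem:Coefficients}
	On the supports of $d\pi$ and $d_0\pi$,
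	\[ d_\pi(\ell)=(\ell_1\cdots\ell_r)^{\frac n2-1}\int_{b\in B_r(\A_f),\ \ell(b)=\ell}\ \prod_pW_{\alpha_p}(b_p)\,db. \]
\end{lem}
\begin{proof}
Fix $p$, and define a function on $GL(r,\Q_p)$ by
\[ f_z(b\kappa)=\prod_i\abs{b_{ii}}^{z_i+i-\frac{r+1}2}, \qquad b\in B_r(\Q_p),\ \kappa\in GL(r,\Z_p). \]
The Haar measure in these coordinates is $\prod\abs{b_{ii}}^{1-i}db\,d\kappa$, so
\[ \int_{B_r(\Q_p)}W_{\alpha_p}(b)\prod_i\abs{b_{ii}}^{z_i+1-\frac n2}db=\int_{GL(r,\Q_p)}W_{\alpha_p}(g)f_z(g)\abs{\det g}^{\frac12-\frac{n-r}2}dg. \]
By Lemma \ref{lem:Support} and the bound $W_{\alpha_p}(b)\ll\abs{\det b}^{-O(1)}$, this converges absolutely when $\Re z_1$ and all $\Re(z_{i+1}-z_i)$ are large.
Integrating first over the upper unipotent subgroup replaces $f_z$ by its Jacquet integral.
By \cite{CS}, that is $\prod_{i<j}(1-p^{-1-z_j+z_i})$ times the normalized spherical $\wbar\psi$-Whittaker function with Satake parameters $p^{-z_i}$.
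What remains is the unramified Rankin-Selberg integral for $GL(n)\times GL(r)$, which equals $\prod_i\det(1-p^{-1/2-z_i}\alpha_p)^{-1}$.
We have obtained the Euler factor of \eqref{eq:dDef}, and the lemma follows on comparing coefficients.
\end{proof}

\subsection{The real place}
By Lemma \ref{lem:Coefficients}, the functional $I_0$ produces the sums in Theorem \ref{thm:Orth}.
The next lemma determines where it is concentrated.

\begin{lem}
\label{lem:Key}
	Let $y\in Y_T$, and let $A$ and $C_1$ be given.
	There is a complex measure $\nu$ on $P(\A)\times\R_+^r$, of total variation $O(T^{O(1)})$, such that
	\[ I_0(\phi;y)=\int\phi\,d\nu+O(T^{-A}) \]
	for all tame $\phi$.
	On the support of $\nu$ we have $\norm{g}\ll T^{O(1)}$ and
	\begin{align}
	\label{eq:Gap}
		\norm{vg}\gg T^{\gap(x)-5^n\eta} \qquad\text{for all } v\in\Q^n\smallsetminus\Q e_n.
	\end{align}
	The exponents $O(1)$ are independent of $A$ and $C_1$.
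\end{lem}
\begin{proof}
We pass from $I_0$ to $I_r$ one row at a time.

\emph{An exact identity.}
Let $1\le j\le r$.
Let $\omega$ be a smooth function on row vectors in $\R^j$, with compact support on which the last coordinate does not vanish, and write $\omega(\xi)=\int_{\R^j}\widehat\omega(z)e(\xi z)\,dz$.
We claim that
\begin{multline}
\label{eq:Step}
	\int_{\R^j}I_j(\phi;u_{j+1}(z)g)\,\widehat\omega(z)\,dz\\
	=\int_{R_j(\R)}\int_{B_{j-1}(\Q)\backslash B^{(j-1)}}\phi_{j-1}(b\rho g,\ell(b\rho))\,db\ \omega(e_j\rho)\,d\rho.
\end{multline}
For $\xi\in\Q^j$, let $\phi_{j,\xi}$ be the Fourier coefficient of $\phi_j$ along $[U_{j+1}]$ at the character $\psi(\xi z)$.
If $b\in B^{(j)}$ and $z$ is real, then $b\,u_{j+1}(z)=u_{j+1}(b_\infty z)\,b$, so
\[ \int_{\R^j}\phi_j(b\,u_{j+1}(z)g,\ell)\,\widehat\omega(z)\,dz=\sum_{\xi\in\Q^j}\omega(\xi b_\infty)\,\phi_{j,\xi}(bg,\ell). \]
The last coordinate of $\xi b_\infty$ is a multiple of $\xi_j$, so only terms with $\xi_j\ne0$ occur.
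Each such $\xi$ is $e_j\gamma$ for a unique $\gamma\in R_j(\Q)$, and then $\phi_{j,\xi}(h,\ell)=\phi_{j-1}(\gamma h,\ell)$.
Since $R_j(\Q)$ represents $B_{j-1}(\Q)\backslash B_j(\Q)$, the left side of \eqref{eq:Step} unfolds to
\[ \int_{B_{j-1}(\Q)\backslash B^{(j)}}\phi_{j-1}(bg,\ell(b))\,\omega(e_jb_\infty)\,db. \]
This is the right side, because $B^{(j)}=B^{(j-1)}R_j(\R)$.
No cuspidality has been used.

\emph{The choice of $\omega$.}
Put $a_T=\diag(T^{n-1},\dots,T,1)$ and $\eta_j=5^{j-1}\eta$, and suppose $g=a_Tg_0\in P(\R)$ with $\norm{g_0}\ll T^{\eta_j}$.
For small $t\in\R^j$, let
\[ \rho(t)=a_T\Bigl(1+\sum_{c\le j}t_cE_{jc}\Bigr)a_T^{-1}, \qquad e_j\rho(t)=\paren{t_1T^{1-j},\dots,t_{j-1}T^{-1},1+t_j}. \]
Take $\kappa\in C_c^\infty(\R^j)$ with integral one and vanishing moments of orders $1$ through $J$.
With $\tau=T^{1+3\eta_j}$, define
\[ \omega(e_j\rho(t))=T^{j(j-1)/2}\tau^j(1+t_j)\kappa(\tau t), \]
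so that $\omega(e_j\rho)\,d\rho=\tau^j\kappa(\tau t)\,dt$.

We have $b\rho(t)g=bg\cdot g_0^{-1}(1+\sum t_cE_{jc})g_0$.
By \eqref{eq:Tame}, the $t$-derivatives of order $a$ of $\phi_{j-1}(b\rho(t)g,\ell(b\rho(t)))$ are therefore $O_a(T^{(1+2\eta_j)a+O(1)})$ on the domain of integration.
By Taylor's theorem, the right side of \eqref{eq:Step} is
\[ I_{j-1}(\phi;g)+O\paren{T^{O(1)-J\eta_j}}. \]
On the left side, $I_j(\phi;u_{j+1}(z)g)\ll(T+\norm{z})^{O(1)}$, while for every $A'$
\[ \widehat\omega(z)\ll_{J,A'}T^{O(1)}\Bigl(1+\max_c\abs{z_c}T^{c-j}/\tau\Bigr)^{-A'}. \]
So we may restrict to $\abs{z_c}\le T^{j+1-c+4\eta_j}$ with a negligible error.
In that range, the off-diagonal entries $z_cT^{c-j-1}$ of $a_T^{-1}u_{j+1}(z)a_T$ are at most $T^{4\eta_j}$ in size.
Hence $u_{j+1}(z)g=a_Tg_0'$ with $\norm{g_0'}\ll T^{\eta_{j+1}}$, and the next step applies.

\emph{The support.}
Start from $g=y$, for which $\|a_T^{-1}y\|\le T^\eta$, and take the $r$ steps with $J$ large.
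Up to $O(T^{-A})$, this expresses $I_0(\phi;y)$ as an integral of the values $I_r(\phi;a_Tg_0)$, $\norm{g_0}\ll T^{5^r\eta}$, against a measure of total variation $O(T^{O(1)})$.
Writing out $I_r$ defines $\nu$.
Its support consists of points $(g,\ell(b))$ of polynomial height, with
\[ g=u\,b\,a_T\,g_0, \qquad u\in N_r(\A),\quad b\in B_r(\A),\quad \ell(b)\in\Box(x). \]

Let $v\in\Q^n\smallsetminus\Q e_n$.
If $(v_1,\dots,v_r)\ne0$, let $i\le r$ be the last index in this range with $v_i\ne0$.
Multiplication by $u$ does not change the first $r$ coordinates, and $b$ is lower triangular, so the $i$-th coordinate of $vuba_T$ is the idele $v_ib_{ii}T^{n-i}$.
Its norm is $T^{n-i}/\ell_i(b)\ge T^{\gap(x)-\eta}$.
Otherwise, the first nonzero coordinate of $v$ has an index $r<i<n$, and the $i$-th coordinate of $vuba_T$ is an idele of norm $T^{n-i}\ge T$.
In both cases $\norm{vuba_T}\ge T^{\gap(x)-\eta}$, and \eqref{eq:Gap} follows.
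\end{proof}

\section{Kuznetsov's Formula}
\label{sect:Kuz}
This section contains the proof of Theorem \ref{thm:Orth}.
We fix
\[ \eta=\frac{1}{8(5^n+c_1)}. \]
Let $f_{\ell,\ell'}$ be the test function which Lemma \ref{lem:Test} attaches to $Q$ and
\[ F(\mu)=\Bigl(\prod\ell_i\prod\ell_i'\Bigr)^{\frac n2-1}V(\ell,\ell',\mu), \]
and consider the kernel $K-K_P$ for this function, restricted to $P(\A)\times P(\A)$:
\[ K'(g,\ell;g',\ell')=\sum_{\gamma\in PGL(n,\Q)\smallsetminus P(\Q)}f_{\ell,\ell'}(g^{-1}\gamma g'). \]
For $y\in Y_T$, let $\mathcal{K}(y)$ be the result of applying $I_0(\,\cdot\,;y)$ in $(g,\ell)$ and the complex conjugate functional, with $r'$ in place of $r$, in $(g',\ell')$.
This is the total contribution of the Kloosterman terms.
By \eqref{eq:Spectral}, \eqref{eq:Diagonal} and Lemma \ref{lem:Coefficients},
\[ \mathcal{K}(y)=c_n'\int\sum_{\ell,\ell'}d_\pi(\ell)\wbar{d_\pi(\ell')}\,\frac{\hat f_{\ell,\ell'}(\pi)}{(\prod\ell_i\prod\ell_i')^{\frac n2-1}}\,\abs{W_{\mu_\pi}(y)}^2\,(d\pi-d_0\pi). \]
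The sum of $\abs{d_\pi(\ell)}$ over $\Box(x)$ is $O(T^{O(1)})$.
So by part (1) of Lemma \ref{lem:Test} and \eqref{eq:Crude}, the expression in Theorem \ref{thm:Orth} differs negligibly from $(c_n')^{-1}\int_{Y_T}\mathcal{K}(y)\,dy$.
As $Y_T$ has volume $O(T^{O(1)})$, it is enough to show that $\mathcal{K}(y)$ is negligible.

By Lemma \ref{lem:Test}, $K'$ is tame in either pair of variables, uniformly when the other has polynomially bounded height.
By the remark after Lemma \ref{lem:Support}, $I_0(\,\cdot\,;y)$ is itself given on tame functions by a measure of polynomial total variation, supported at polynomial height.
We may therefore apply Lemma \ref{lem:Key} in each pair of variables in turn, and obtain
\[ \mathcal{K}(y)=\iint K'(g,\ell;g',\ell')\,d\nu(g,\ell)\,d\wbar{\nu'}(g',\ell')+O(T^{-A}), \]
where $\nu'$ is the measure attached to $x'$.

We claim that the integrand vanishes.
If not, there is some $\gamma\in GL(n,\Q)$ which does not preserve $\Q e_n$ and satisfies $\gamma g'=zgh$, with $z\in\A^\times$ and $\norm{h}\ll T^{c_1\eta}$.
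Since $e_ng=e_ng'=e_n$, we have
\[ \norm{e_n\gamma g'}=\abs{z}_\A\norm{e_nh}, \qquad \norm{e_n\gamma^{-1}g}=\abs{z}_\A^{-1}\norm{e_nh^{-1}}. \]
Neither $e_n\gamma$ nor $e_n\gamma^{-1}$ lies in $\Q e_n$.
Multiplying the two equations and using \eqref{eq:Gap} gives
\[ T^{\gap(x)+\gap(x')-2\cdot5^n\eta}\ll T^{2c_1\eta}. \]
By the choice of $\eta$, this says $T^{1/4}\ll1$, which is false for large $T$.
\qed

\section{The Recipe}
We turn to Theorem \ref{thm:Recipe}.
The case $m=0$ is Theorem \ref{thm:Orth} with $r=r'=0$, since $Q_p$ is bounded and has mean zero on $SU(n)$.
Assume $m\ge1$.
We will compare the Fourier transforms in $s$ of the two sides, at each frequency $x\in\R^m$ separately.

\subsection{The choice of functional equation}
\begin{lem}
\label{lem:Cut}
	For each $x\in\R^m$ there is a subset $S=S(x)$, an ordering $x^+$ of $(x_j)_{j\notin S}$ and an ordering $x^-$ of $(n-x_i)_{i\in S}$ such that
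	\[ \gap(x^+)+\gap(x^-)\ge\tfrac12. \]
	If $\norm{x-n1_{S'}}_\infty\le\frac14$, where $1_{S'}$ is the indicator vector of a subset $S'$, then $S(x)=S'$.
\end{lem}
\begin{proof}
Relabel so that $x_1\le\dots\le x_m$.
For $0\le j\le m$, consider
\[ S=\set{j+1,\dots,m}, \qquad x^+=(x_j,\dots,x_1), \qquad x^-=(n-x_{j+1},\dots,n-x_m). \]
Then $\gap(x^\pm)=\min(1,\lambda_j^\pm)$, where
\[ \lambda_j^+=\min_{a\le j}\,(n-1-j+a-x_a), \qquad \lambda_j^-=\min_{b>j}\,(x_b-b+j). \]
For $a\le j<b$ we have $x_a\le x_b$ and $b-a\le m-1$, so $\lambda_j^++\lambda_j^-\ge n-m\ge1$.

Choose the least $j$ with $\lambda_j^-\ge-\frac12$; it exists because $\lambda_m^-=\infty$.
If $j\ge1$, then $\lambda_{j-1}^-<-\frac12$, so some $b\ge j$ has $x_b<m-j+\frac12$.
The same bound holds for $x_1,\dots,x_j$, and hence $\lambda_j^+>n-m-\frac12\ge\frac12$.
If $j=0$, then $\lambda_j^+=\infty$.
The three inequalities for $\lambda_j^+$, $\lambda_j^-$ and their sum give the first claim.

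For the second, $S'=\set{j'+1,\dots,m}$ for some $j'$.
If $j<j'$, taking $b=j'$ gives $\lambda_j^-\le-\frac34$, while $\lambda_{j'}^-\ge n-\frac14-m>0$.
So we chose $j=j'$.
\end{proof}

\subsection{The transform at one frequency}
Define
\[ \beta(s)=\Delta(s)\exp\paren{s_1^2+\dots+s_m^2}, \qquad G_S(s,\mu)=T^{n(s_S-s_{S_0})}\frac{\chi_S(s,\mu)}{\chi_{S_0}(s,\mu)}, \]
and
\[ \mathcal{F}_Q(x)=\int H(\mu_\pi)Q(\pi)\int_{\Re s=0}\beta(s)L_{S_0}(s,\pi)\,T^{\langle x-n1_{S_0},s\rangle}\frac{ds}{(2\pi i)^m}\,w(\mu_\pi)\,d\pi. \]
In this subsection, $x$ lies in a fixed bounded set.
We cut off every contour at $\abs{\Im s_i}\le T^{1/4}$.
Because of the Gaussian in $\beta$, this truncation and the horizontal segments that arise in contour shifts contribute negligibly.
On the truncated contours, $G_S$ is holomorphic and bounded by \eqref{eq:Stirling}, and we meet no pole of an $L(\frac12\pm s_i,\cdot)$.

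Let $S=S(x)$.
Let $z$ and $z'$ be the tuples $(s_j)_{j\notin S}$ and $(-s_i)_{i\in S}$, ordered as in Lemma \ref{lem:Cut}, and let $r$ and $r'$ be their lengths.
The functional equation says that $\chi_SL_S$ does not depend on $S$, so
\[ L_{S_0}(s,\pi)\,T^{\langle x-n1_{S_0},s\rangle}=G_S(s,\mu_\pi)L_S(s,\pi)\,T^{\langle x^+,z\rangle+\langle x^-,z'\rangle}. \]
Move to $\Re z=\sigma_r$, $\Re z'=\sigma_{r'}$, and insert \eqref{eq:dDef} for $\pi$ and $\tilde\pi$.
The inner integral in $\mathcal{F}_Q(x)$, multiplied by $H(\mu_\pi)$, becomes
\[ \sum_{\ell,\ell'}d_\pi(\ell)\wbar{d_\pi(\ell')}\,V_0(\ell,\ell',\mu_\pi), \]
where
\[ V_0(\ell,\ell',\mu)=H(\mu)\int\beta(s)Z(z)Z(z')\,G_S(s,\mu)\prod_i\Bigl(\frac{T^{x_i^+}}{\ell_i}\Bigr)^{z_i}\prod_i\Bigl(\frac{T^{x_i^-}}{\ell_i'}\Bigr)^{z_i'}\frac{ds}{(2\pi i)^m}. \]

The factor $\Delta$ makes $\beta(s)Z(z)Z(z')$ entire, so each contour can be moved in either direction.
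If one of the ratios $T^{x_i^+}/\ell_i$, $T^{x_i^-}/\ell_i'$ lies outside $[T^{-\eta/2},T^{\eta/2}]$, moving the corresponding contour far enough shows that
\[ V_0\ll_AT^{-A}\ell^{-\sigma_r}(\ell')^{-\sigma_{r'}}. \]
These terms sum to a negligible amount, for both measures.
We may thus replace $V_0$ by its product $V$ with a smooth cutoff supported on $\Box(x^+)\times\Box(x^-)$.

To check band-limitation, note that along $\ia$ the derivatives of $\log G_S$ of order $a\ge1$ are $O_a(T^{1-a})$, by \eqref{eq:Phase} and the line following it.
If $R_0$ is a large constant and $\norm{\xi}\ge R_0$, then the derivative of $\log G_S-\langle\mu,\xi\rangle$ in the direction $i\xi/\norm{\xi}$ has size $\asymp\norm{\xi}$.
Each integration by parts in $\int HG_Se^{-\langle\mu,\xi\rangle}d\mu$ therefore saves a factor $T^\epsilon\norm{\xi}$.
Derivatives in $\log\ell_i$ and $\log\ell_i'$ only introduce polynomials in $s$, which the Gaussian absorbs.
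So $V$ satisfies the hypotheses of Theorem \ref{thm:Orth}.

We apply that theorem to replace $d\pi$ by $d_0\pi$, remove the cutoff, and sum the Dirichlet series again.
It remains to integrate $QL_S$ over the $\alpha_p$.
The Schur functions attached to partitions with at most $n-1$ parts are distinct irreducible characters of $SU(n)$.
Since $r,r'\le n-1$, Cauchy's identity gives
\begin{align}
\label{eq:Cauchy}
	\int_{SU(n)}\prod_{j\le r}\det(1-a_j\alpha)^{-1}\prod_{i\le r'}\det(1-a_i'\alpha^{-1})^{-1}\,d\alpha=\prod_{i,j}(1-a_ja_i')^{-1}
\end{align}
for $\abs{a_j},\abs{a_i'}<1$.
Hence
\[ \int QL_S(s,\pi)\prod_pd\alpha_p=Z_S(s)\,\vartheta_Q(s,\mu), \qquad \vartheta_1=1. \]
For $Q=Q_pQ_q$, the correction $\vartheta_Q$ involves only the Euler factors at $p$ and $q$.
It is holomorphic for $\Re z_j,\Re z_i'\ge0$ and is $O(c_{p,q})$ there, because $Q_p$ is bounded with mean zero and the Euler factor of $L_S$ at $p$ is $1+O(p^{-1/2})$.

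As $\beta Z_S$ is entire, we may return to $\Re s=0$.
For $Q=Q_pQ_q$, this gives
\begin{align}
\label{eq:FQ}
	\mathcal{F}_Q(x)\ll c_{p,q}\norm{H}+T^{-A}.
\end{align}
For $Q=1$, it shows that $\mathcal{F}_1(x)-\mathcal{G}_{S(x)}(x)$ is negligible, where
\[ \mathcal{G}_S(x)=\int_{\ia}H(\mu)\int_{\Re s=0}\beta(s)Z_S(s)G_S(s,\mu)\,T^{\langle x-n1_S,s\rangle}\frac{ds}{(2\pi i)^m}\,w(\mu)\,\spec(\mu)\,d\mu. \]
If $S'\ne S(x)$, then by Lemma \ref{lem:Cut} some coordinate of $x-n1_{S'}$ exceeds $\frac14$ in absolute value.
Shifting the contour in that variable shows that $\mathcal{G}_{S'}(x)$ is negligible.
Therefore
\begin{align}
\label{eq:F1}
	\mathcal{E}(x):=\mathcal{F}_1(x)-\sum_S\mathcal{G}_S(x)\ll_AT^{-A},
\end{align}
uniformly on any fixed bounded set.

\subsection{The proof of Theorem \ref{thm:Recipe}}
Let $\Phi(s)$ be the difference of the two integrals in the first assertion.
It is holomorphic for $\abs{\Re s_i}<\frac12$, and $\Delta\Phi\ll(T+\norm{s})^{O(1)}$ for $\abs{\Re s_i}\le\frac13$.
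By construction,
\[ \mathcal{E}(x)=\int_{\Re s=0}\beta(s)\Phi(s)\,T^{\langle x-n1_{S_0},s\rangle}\frac{ds}{(2\pi i)^m}. \]
Shifting to $\Re s_i=\pm\frac13$ gives $\mathcal{E}(x)\ll T^{C-\norm{x}_1/3}$ for all $x\in\R^m$, with $C$ depending only on $n$.
So for $\abs{\Re s_i}\le\frac14$, Fourier inversion gives
\[ \beta(s)\Phi(s)\,T^{-ns_{S_0}}=(\log T)^m\int_{\R^m}\mathcal{E}(x)\,T^{-\langle x,s\rangle}dx. \]
Given $A$, choose a constant $X_0$ so large that the range $\norm{x}_1>X_0$ contributes $O(T^{-A})$.
The remaining range is negligible by \eqref{eq:F1}.
Thus $\Delta\Phi$ is negligible for bounded $s$ with $\abs{\Re s_i}\le\frac14$, and the first assertion follows from \eqref{eq:Divide} with $\rho=\frac1{20}$.

For \eqref{eq:Twisted}, apply the same inversion to $\mathcal{F}_Q$ and use \eqref{eq:FQ}.
When $s\ll1/\log T$ and $\norm{x}_1\le X_0$, the factors $T^{-\langle x,s\rangle}$ and $T^{ns_{S_0}}$ are bounded, and we conclude by \eqref{eq:Divide} with $\rho=1/\log T$.
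\qed

\section{The Weyl Law}
\label{sect:Weyl}
\subsection{The proof of Theorem \ref{thm:Cusp}}
We suppress negligible terms.
For $s\ll1/\log T$, the main term of Theorem \ref{thm:Recipe} is $O(\norm{H}(\log T)^{O(1)})$, by \eqref{eq:Stirling} and \eqref{eq:Divide}.
We also have
\begin{gather*}
\abs{L(\tfrac12+t,\pi)}^{2k}=L_{S_0}\paren{(t,\dots,t,-\bar t,\dots,-\bar t),\pi},\\
\abs{L_{S_0}(s,\pi)}\le\sum_t\abs{L(\tfrac12+t,\pi)}^{2k},
\end{gather*}
where $t$ runs through $0$, the $s_j$ with $j\le k$, and the $-\wbar{s_i}$ with $i>k$.
Hence
\begin{align}
\label{eq:Abs}
	\int H\abs{L_{S_0}}\,w\,d\pi\ll\norm{H}(\log T)^{O(1)}.
\end{align}

Put $\Sigma=\sum_{p\le T^\eta}Q_p$.
This is real on the support of $H\,d\pi$, since there $\mu\in\ia$ and $\wbar{\alpha_p}=\alpha_p^{-1}$.
As $\sum_{p,q}c_{p,q}\ll T^\eta$, the bound \eqref{eq:Twisted} gives in the same way
\begin{align}
\label{eq:Variance}
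	\int H\abs{L_{S_0}}\,\Sigma^2\,w\,d\pi\ll T^\eta\norm{H}(\log T)^{O(1)}.
\end{align}

Suppose $\pi$ lies in the continuous spectrum, and take one of its cuspidal summands.
The central character of that summand is everywhere unramified, so it is $\abs{\cdot}^{it}$ for some real $t$.
The parameters belonging to the summand then satisfy $\mu_I=it$ and $\alpha_{p,J}=p^{-it}$, and hence $E_p(\pi)=0$ for every $p$.
On the other hand, for $\mu\in\ia$, $E_p$ is a nonnegative trigonometric polynomial on the maximal torus of $SU(n)$, and it is not identically zero because each $\alpha_{p,J}$ is a nontrivial character.
Its integral in \eqref{eq:Qp} is thus a positive continuous function of the point $(p^{\mu_1},\dots,p^{\mu_n})$ of a compact torus.
So $Q_p(\pi)\gg1$, and $\Sigma\gg T^\eta/\log T$ on the continuous spectrum.
By \eqref{eq:Variance}, the continuous spectrum contributes $O(T^{-\eta}\norm{H}(\log T)^{O(1)})$ to the left side of Theorem \ref{thm:Recipe}.

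By \eqref{eq:wAsymp} and \eqref{eq:Abs}, we may now replace $w$ by $1$ on both sides at a cost of $O(T^{-\delta}\norm{H})$.

It remains to simplify the main term.
Consider a subset with $\abs{S}\ne k$.
Since $n\ge3$, on each connected component of the set of points in general position there are two coordinates $\mu_i,\mu_j$ whose imaginary parts have the same sign.
They are distinct, so $\abs{\log\abs{\mu_j/\mu_i}}\gg1$ on that part of $T\Omega_0$.
By \eqref{eq:Phase}, $(\partial_{\mu_i}-\partial_{\mu_j})\log(\chi_S/\chi_{S_0})$ has size $\asymp1$ there, and integration by parts shows that $\int H\,(\chi_S/\chi_{S_0})\,\spec\,d\mu$ is negligible.
For $\abs{S}=k$, \eqref{eq:Stirling} gives
\[ \chi_S/\chi_{S_0}=\cond(\mu)^{s_{S_0}-s_S}+O(1/T). \]
Multiply these estimates by $\Delta Z_S$, sum over $S$, and apply \eqref{eq:Divide} with $\rho=1/\log T$.
This replaces the sum over $S$ by $\mathcal{P}_k(s,\log\cond(\mu))$, with an error $O(T^{-1}\norm{H}(\log T)^{O(1)})$.
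\qed

\subsection{The proof of Theorem \ref{thm:Main}}
Let $\mathcal{R}$ be either $T\Omega$ or $\mathcal{B}$, and take $U=T^{1/2}$ or $U=M^{1/3}$, respectively.
Choose $\Omega_0$ to be a neighborhood of $\Omega$, or of the permutations of $\mu'$.
Convolving indicator functions with a radial bump of radius $U$ gives weights $H^-\le1_{\mathcal{R}}\le H^+\le1$ which agree except within distance $2U$ of the boundary of $\mathcal{R}$.
That region has volume $O(T^{n-1-2/5})$ in the first case, by the hypothesis on the Minkowski dimension, and $O(M^{n-1-2/3})$ in the second.
The summands are nonnegative, and $\mathcal{P}_k(\log\cond)\,\spec\ll T^D(\log T)^{k^2}$ on $T\Omega_0$.
Both formulae follow from Theorem \ref{thm:Cusp} at $s=0$, applied to $H^+$ and $H^-$.
\qed

\subsection{The proof of Corollary \ref{cor:Zeros}}
We may assume $\epsilon<1$.
Let $k=\lfloor\frac{n-1}2\rfloor$, and let $H$ be a weight with $\norm{H}\gg1$, supported within $T^\epsilon$ of the permutations of $T\mu'$.
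Put
\[ \Xi_\varphi(z)=e^{z/2}L\paren{\tfrac12+\tfrac{z}{n\log T},\varphi}, \]
and write $\langle\cdot\rangle$ for the sum over $\mathcal{S}$ against $H(\mu_\varphi)/L(1,\Ad\varphi)$.

Let $\Pi$ be a uniformly random orthogonal projection of rank $k$ on $\C^{2k}$, and set $u_i=\Pi_{ii}-\frac12$.
For this conjugacy class, Harish-Chandra's integral formula \cite{HC} says that
\[ \sum_{\abs{S}=k}\frac{e^{-z_S}}{\prod_{i\in S,\,j\notin S}(z_j-z_i)}=\frac{g_k}{(k^2)!}\,\mathbb{E}\exp\Bigl(-\sum_iz_i\Pi_{ii}\Bigr). \]
We have $\log\cond(\mu)=n\log T+O(1)$ on the support of $H$.
So by Theorem \ref{thm:Cusp}, \eqref{eq:Pk} and \eqref{eq:Divide}, as $T\to\infty$,
\[ \frac{\bigl\langle\prod_{j\le k}\Xi_\varphi(z_j)\prod_{i>k}\wbar{\Xi_\varphi(-\wbar{z_i})}\bigr\rangle}{\bigl\langle\abs{\Xi_\varphi(0)}^{2k}\bigr\rangle}\longrightarrow\mathbb{E}\exp\Bigl(-\sum_iz_iu_i\Bigr), \]
uniformly on compact sets.
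Taking $z_1\in\set{0,z}$, $z_{2k}\in\set{0,-\bar z}$ and the other variables zero, we find
\begin{align*}
\frac{\bigl\langle\abs{\Xi_\varphi(0)}^{2k-2}\abs{\Xi_\varphi(z)-\Xi_\varphi(0)}^2\bigr\rangle}{\bigl\langle\abs{\Xi_\varphi(0)}^{2k}\bigr\rangle}
\longrightarrow&\ \mathbb{E}\paren{e^{-zu_1}-1}\paren{e^{\bar zu_{2k}}-1}\\
\le&\ \mathbb{E}\bigl(e^{\abs{zu_1}}-1\bigr)^2,
\end{align*}
by Cauchy-Schwarz.
The density of $u_1$ on $[-\frac12,\frac12]$ is proportional to $(1-4u^2)^{k-1}$, and hence is $O(\sqrt{k}\,e^{-4ku^2})$ with an absolute constant.
The last expectation is therefore at most $\frac12$ on the circle $\abs{z}=c'\sqrt{k}$, for a small absolute constant $c'>0$.

Now average over this circle.
For large $T$, there is some $\varphi$ with $H(\mu_\varphi)>0$ for which the mean of $\abs{\Xi_\varphi(z)-\Xi_\varphi(0)}^2$ on the circle is strictly less than $\abs{\Xi_\varphi(0)}^2$.
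Parseval's identity and Cauchy-Schwarz, applied to the Taylor series, give
\[ \abs{\Xi_\varphi(z)-\Xi_\varphi(0)}^2<\tfrac13\abs{\Xi_\varphi(0)}^2 \qquad\text{for }\abs{z}\le\tfrac12c'\sqrt{k}. \]
So $\Xi_\varphi$ has no zero on that disc.
Since $k\ge n/4$, the corollary follows.
\qed

\begin{thebibliography}{99}

\bibitem{Baruch} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. \textbf{158} (2003).

\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

\bibitem{Blomer} V. Blomer, \emph{Density theorems for $GL(n)$}, Invent. Math. \textbf{232} (2023).

\bibitem{BB} V. Blomer and J. Buttcane, \emph{On the subconvexity problem for $L$-functions on $GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem{BBM} V. Blomer, J. Buttcane and P. Maga, \emph{Applications of the Kuznetsov formula on $GL(3)$ II: the level aspect}, Math. Ann. \textbf{369} (2017).

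\bibitem{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. \textbf{265} (2006).

\bibitem{But} J. Buttcane, \emph{Kuznetsov, Petersson and Weyl on $GL(3)$, I: The principal series forms}, arXiv preprint, 2017.

\bibitem{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II: The Whittaker function}, Compositio Math. \textbf{41} (1980).

\bibitem{CLMR8} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, \emph{The eighth moment of Dirichlet $L$-functions II}, Duke Math. J. \textbf{173} (2024).

\bibitem{CLMR6} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, \emph{The sixth moment of Dirichlet $L$-functions at the central point}, arXiv:2409.01457.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005).

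\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem{DJN} J. Dobrowolski, S. Jana and R. Nunes, \emph{Regularized spectral expansion of a Rankin-Selberg period and moments}, arXiv:2609.01358.

\bibitem{FL} T. Finis and E. Lapid, \emph{On the remainder term of the Weyl law for congruence subgroups of Chevalley groups}, Duke Math. J. \textbf{170} (2021).

\bibitem{GK} D. Goldfeld and A. Kontorovich, \emph{On the determination of the Plancherel measure for Lebedev-Whittaker transforms on $GL(n)$}, Acta Arith. \textbf{155} (2012).

\bibitem{Hall} R. R. Hall, \emph{A Wirtinger type inequality and the spacing of the zeros of the Riemann zeta-function}, J. Number Theory \textbf{93} (2002).

\bibitem{HC} Harish-Chandra, \emph{Differential operators on a semisimple Lie algebra}, Amer. J. Math. \textbf{79} (1957).

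\bibitem{Helgason} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{Ivic} A. Ivi\'c, \emph{On the moments of Hecke series at central points}, Funct. Approx. Comment. Math. \textbf{30} (2002).

\bibitem{JPSS} H. Jacquet, I. I. Piatetskii-Shapiro and J. Shalika, \emph{Rankin-Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981).

\bibitem{Jana} S. Jana, \emph{The second moment of $GL(n)\times GL(n)$ Rankin-Selberg $L$-functions}, arXiv:2012.07817.

\bibitem{JN} S. Jana and R. Nunes, \emph{Moments of $L$-functions via a relative trace formula}, arXiv:2309.06461.

\bibitem{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, and \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. \textbf{214} (2000).

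\bibitem{LLSS} J.-S. Li, D. Liu, F. Su and B. Sun, \emph{Rankin-Selberg convolutions for $GL(n)\times GL(n)$ and $GL(n)\times GL(n-1)$ for principal series representations}, Sci. China Math. \textbf{66} (2023).

\bibitem{LV} E. Lindenstrauss and A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem{MPPR} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem{Nelson} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{Qi} Z. Qi, \emph{Proof of the strong Ivi\'c conjecture for the cubic moment of Maass-form $L$-functions}, arXiv:2201.03198.

\bibitem{Stade} E. Stade, \emph{Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals}, Israel J. Math. \textbf{127} (2002).

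\bibitem{Wallach} N. R. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem{Yang} L. Yang, \emph{Relative trace formula and $L$-functions for $GL(n+1)\times GL(n)$}, arXiv:2303.02225.

\end{thebibliography}

\end{document}
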